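\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{ddd}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\hB}{\hspace*{\fill}$\square$}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\Catp}{\mathbf{Cat}^{\mathrm{perf}}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\Orb}{\mathbf{Orb}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\VCyc}{\mathcal{VC}\mathrm{yc}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
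\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cof}{Cof}

\title{The Farrell--Jones conjecture for finite extensions\\
via multiplicative induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $K$-theoretic Farrell--Jones conjecture with coefficients in
stable $\infty$-categories passes from a group to every group which contains it
with finite index. In particular, the conjecture is equivalent to its variant with
finite wreath products. The main tool is borrowed from equivariant $KK$-theory:
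multiplicative induction becomes exact once induced objects are discarded.
\end{abstract}

\tableofcontents

\section{Introduction}

Let a discrete group $G$ act on a small, idempotent complete, stable
$\infty$-category $\cC$. The homotopy orbit category $\cC_{hG}$ plays the role of a
crossed product, and one would like to recover its non-connective $K$-theory from
that of the categories $\cC_{hL}$ for small subgroups $L$ of $G$. For every family
of subgroups $\cF$ there is an assembly map
\begin{equation}\label{assembly}
\colim_{G/L\in G_{\cF}\Orb} K(\cC_{hL})\to K(\cC_{hG})\ ,
\end{equation}
where $G_{\cF}\Orb$ is the category of transitive $G$-sets with stabilizers in
$\cF$. We say that $G$ \emph{satisfies the Farrell--Jones conjecture relative to}
$\cF$ if \eqref{assembly} is an equivalence for every $\cC$. If no family is
mentioned, then we mean the family $\VCyc$ of virtually cyclic subgroups. This is
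the $K$-theoretic conjecture with coefficients in higher categories of
\cite{BCKW}, \cite{BKW}, see also \cite[Ch.~13]{Lueck}.\footnote{These references
also allow left-exact $\infty$-categories as coefficients. Stabilization and
idempotent completion commute with homotopy orbits and do not change $K$-theory, so
the conjecture is the same.}

\begin{ex}
If $\cC=\Perf(R)$ for a ring $R$ and the action is trivial, then
$\cC_{hG}\simeq \Perf(R[G])$, and \eqref{assembly} is the assembly map of
Farrell and Jones \cite{FJ} in the form given by Davis and L\"uck \cite{DL}. For a
torsion-free group the conjecture implies that the Whitehead group of $G$ and the
reduced projective class group of $\Z[G]$ vanish. Other choices of $\cC$ give the
conjecture with coefficients in additive categories \cite{BR} and the conjecture
for Waldhausen's $A$-theory. \hB
\end{ex}

\begin{ex}\label{exinherit}
The class of groups satisfying the conjecture is known to be closed under
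subgroups, finite products and filtered colimits. Closure under overgroups of
finite index has remained an open problem. It is customary to circumvent this
problem by strengthening the conjecture: one says that $H$ satisfies the conjecture
\emph{with finite wreath products} if $H\wr F=H^{F}\rtimes F$ satisfies it for every
finite group $F$. This property does pass to overgroups of finite index. The device
goes back to Farrell and Roushon \cite{FR} and is used, e.g., in \cite{BLRR},
\cite{BKW} and \cite{Lueck}. It has a price, since the wreath products have to be
carried through the geometric arguments for each class of groups. \hB
\end{ex}

The main result of this paper solves the problem.

\begin{theorem}[Theorem \ref{main1}]\label{main}
Let $H$ be a subgroup of finite index in $G$. If $H$ satisfies the Farrell--Jones
conjecture, then so does $G$.
\end{theorem}

Thus the validity of the conjecture is a commensurability invariant. The next
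statement shows that the strengthening in Example \ref{exinherit} is automatic. It
also improves the known criterion for extensions, which asks for the preimages of
all virtually cyclic subgroups.

\begin{kor}[Corollary \ref{cons1}]\label{cons}\mbox{}
\begin{enumerate}
\item A group satisfies the Farrell--Jones conjecture if and only if it satisfies
the conjecture with finite wreath products.
\item Let $\phi:G\to Q$ be a homomorphism. If $Q$ satisfies the conjecture, and if
$\phi^{-1}(C)$ does so for every trivial or infinite cyclic subgroup $C$ of $Q$,
then $G$ satisfies the conjecture.
\end{enumerate}
\end{kor}

Virtually cyclic groups play no special role in the proof of Theorem \ref{main}. For
a family $\cF$ of subgroups of $H$ we set
\begin{equation}\label{family}
N(\cF):=\{L\subseteq G\mid g^{-1}Lg\cap H\in \cF \text{ for all $g$ in $G$}\}\ .
\end{equation}

\begin{theorem}[Theorem \ref{fam1}]\label{fam}
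Let $H$ be a subgroup of finite index in $G$. If $H$ satisfies the Farrell--Jones
conjecture relative to $\cF$, then $G$ satisfies it relative to $N(\cF)$.
\end{theorem}

We now describe the method. Its starting point is an observation of Bunke
\cite[Sec.~3.3]{Bunke} about crossed products of $C^{*}$-algebras by a finite group.
Multiplicative induction on equivariant $KK$-theory is not exact. But its
composition with the cofibre of the assembly map for the proper subgroups is exact,
since all mixed terms in a tensor power are induced. Bunke uses this to calculate
$K$-groups. We use it to transport the validity of an isomorphism conjecture.

Let $G\Cat$ denote the $\infty$-category of coefficient categories with
$G$-action. By an \emph{invariant} on $G\Cat$ we mean a spectrum-valued functor
which is localizing and preserves filtered colimits. An example is
$\cA\mapsto K((\cC\otimes\cA)_{hG})$. If $H$ has finite index in $G$, then we have the
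multiplicative induction $N:H\Cat\to G\Cat$, $\cA\mapsto\cA^{\otimes G/H}$. The
analogue of Bunke's observation reads as follows.

\begin{prop}[Proposition \ref{power1}]\label{power}
Let $E$ be an invariant on $G\Cat$. Assume that $E\circ\Ind_{L}^{G}\simeq 0$ for every
subgroup $L$ of $G$ which does not act transitively on $G/H$. Then $E\circ N$ is an
invariant on $H\Cat$.
\end{prop}

We want to apply this to the cofibre $E$ of the assembly map for $G$, whose
vanishing on the induced categories will be an induction hypothesis. The difficulty
is that $E\circ N$ is not presented as $K$-theory with some coefficients, so the
conjecture for $H$ seems to say nothing about it. The second ingredient removes this
obstacle. Note that every invariant has an assembly map, see Section \ref{seccof}.

\begin{theorem}[Theorem \ref{detect1}]\label{detect}
If a group satisfies the Farrell--Jones conjecture relative to $\cF$, then the
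assembly map relative to $\cF$ is an equivalence for every invariant.
\end{theorem}

\begin{rem}
Theorem \ref{detect} belongs to the circle of ideas of Efimov's rigidity theorem
\cite{Efimov}. It can be deduced from his duality for localizing motives over a rigid
monoidal category, and we claim no originality for the method, which consists of
resolving by categories that are exhausted by trace-class functors. We give a direct
proof of the case we need. Motivic formulations of isomorphism conjectures were
studied earlier by Balmer and Tabuada \cite{BT} and by Reis \cite{Reis}.

The filtration in the proof of Proposition \ref{power} is the categorical version of
the one in \cite[Sec.~2.2]{Bunke}, where it is credited to \cite{CEKN}. For finite
groups, multiplicative norms on equivariant localizing motives have been constructed by
Hilman and Ramzi \cite{HR}. In the setting of the Baum--Connes conjecture, finite wreath
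products of hyperbolic groups were treated by Nishikawa and Petrosyan \cite{NP}. \hB
\end{rem}

\begin{rem}
The body of the paper is written for $k$-linear categories, where $k$ is any fixed
commutative ring spectrum. The statements above are the case of the sphere spectrum.
For $k=\Z$ we obtain the same results for the conjecture with coefficients in
dg-categories.

The test categories in the proof of Theorem \ref{detect} are not required to come from
additive categories. So we do not prove that the conjecture for additive coefficients,
taken on its own, passes to overgroups of finite index. We also make no assertion about
$L$-theory or about the Baum--Connes conjecture. \hB
\end{rem}

\section{Some homotopy theory}

\subsection{Categories with a group action}\label{seccat}

Let $\Catp$ be the $\infty$-category of small, idempotent complete, stable
$\infty$-categories and exact functors. We fix a commutative ring spectrum $k$ and let
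$\Cat$ denote the $\infty$-category of $\Perf(k)$-modules in $\Catp$. It is presentably
symmetric monoidal and semi-additive, with tensor unit $\one:=\Perf(k)$. Its limits and
colimits can be calculated in $\Catp$. From now on, the Farrell--Jones conjecture
refers to coefficients in $\Cat$.

For $\cA$ in $\Cat$ we write $\widehat\cA$ for the ind-completion, and $\map(a,a')$ for
the $k$-module of morphisms between two objects. A set of objects \emph{generates}
$\cA$ if no proper thick subcategory contains it. An exact functor is fully faithful as
soon as it is so on a set of generators. For a group $G$ we set
$G\Cat:=\Fun(BG,\Cat)$ and equip it with the pointwise tensor product.

We will use the following standard facts, see \cite[Sec.~3 and 5]{BGT} and
\cite{BCKW}.
\begin{enumerate}
\item The category $\cA\otimes\cB$ is generated by the objects $a\otimes b$, and
\begin{equation}\label{tensor}
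\map(a\otimes b,a'\otimes b')\simeq\map(a,a')\otimes_{k}\map(b,b')\ .
\end{equation}
By compactness of $a$ and $b$ this remains true for $a'$ in $\widehat\cA$ and $b'$ in
$\widehat\cB$.
\item For $\cA$ in $G\Cat$, the category $\cA_{hG}:=\colim_{BG}\cA$ is generated by the
images $[a]$ of the objects of $\cA$, and
\begin{equation}\label{orbits}
\map([a],[a'])\simeq\bigoplus_{g\in G}\map(a,ga')\ .
\end{equation}
\item A sequence $\cA\to\cB\to\cC$ in $\Cat$ is called \emph{exact} if the first
functor is fully faithful and $\cC$ is its cofibre $\cB/\cA$. In this case $\cA$ is the
kernel of $\cB\to\cC$. For every $b'$ in $\cB$ there is a map $b'\to\lambda b'$ in
$\widehat\cB$ whose fibre belongs to $\widehat\cA$ and which satisfies
$\map(a,\lambda b')\simeq0$ for all $a$ in $\cA$. These two properties characterize
$\lambda b'$, and
\begin{equation}\label{quotient}
\map_{\cC}(b,b')\simeq\map(b,\lambda b')\quad\text{for $b$ in $\cB$}\ .
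\end{equation}
\end{enumerate}
A sequence in $G\Cat$ is exact if its underlying sequence is. The functors
$\cA\otimes-$ and $(-)_{hG}$ preserve colimits, and by \eqref{tensor} and
\eqref{orbits} they preserve fully faithful functors. Hence they preserve exact
sequences.

The functor $T\mapsto\one[T]:=\coprod_{T}\one$ from sets to $\Cat$ preserves coproducts
and is symmetric monoidal for the cartesian product. For a $G$-set $T$ and $\cA$ in
$G\Cat$ we set $\cA[T]:=\cA\otimes\one[T]$ in $G\Cat$. For a subgroup $L$ we let
$\Ind_{L}^{G}:L\Cat\to G\Cat$ be the left adjoint of the restriction. Its underlying
category is a coproduct indexed by $G/L$, so it preserves exact sequences. Omitting
restrictions from the notation, we have
\begin{equation}\label{projection}
\Ind_{L}^{G}(\cB[T])\simeq(\Ind_{L}^{G}\cB)[T]\ ,\quad
\cA[G/L]\simeq\Ind_{L}^{G}\cA\ ,\quad \cA[G/L]_{hG}\simeq\cA_{hL}\ .
\end{equation}

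\subsection{Invariants}

\begin{ddd}
An invariant on $G\Cat$ is a functor $E:G\Cat\to\Sp$ which preserves the zero object
and filtered colimits, and which sends exact sequences to fibre sequences.
\end{ddd}

An invariant preserves all coproducts. Colimits of invariants are invariants. If $E$ is
an invariant on $G\Cat$, then so is $E(\cA\otimes-)$ for every $\cA$. Furthermore,
precomposition with an induction functor, or with the restriction along a group
homomorphism, sends invariants to invariants.

\begin{ex}
For $\cC$ in $G\Cat$ we have the invariant
\[K_{\cC}(\cA):=K((\cC\otimes\cA)_{hG})\ .\]
It satisfies $K_{\cC}(\one[G/L])\simeq K(\cC_{hL})$ and
$K_{\cC}(\cA\otimes\cB)\simeq K_{\cC\otimes\cA}(\cB)$. \hB
\end{ex}

We need one theorem about $K$-theory, due to Blumberg, Gepner and Tabuada
\cite[Thm.~8.7 and Thm.~9.8]{BGT}. There is a functor $U$ from $\Catp$ to a presentable
stable $\infty$-category with the following properties. Every functor $\Catp\to\Sp$
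which preserves filtered colimits and sends exact sequences to fibre sequences is the
composition of $U$ with a colimit preserving functor. Moreover, there is a natural
equivalence $K(\cY)\simeq\map(U(\Sp^{\omega}),U(\cY))$, under which the class of an
object of $\cY$ is induced by the functor $\Sp^{\omega}\to\cY$ classifying it.

\begin{lem}\label{action}
Let $E$ be an invariant on $G\Cat$, let $\cA$ be in $G\Cat$, and let $y$ be in
$\pi_{j}E(\cA)$. There is a transformation
\[\tau_{y}:\Sigma^{j}K(\cX)\to E(\cX\otimes\cA)\ ,\]
natural in $\cX$ in $\Cat$ (equipped with the trivial action), which sends the class of
an object $x$ of $\cX$ to the image of $y$ under the functor
$x\otimes-:\cA\to\cX\otimes\cA$.
\end{lem}
\begin{proof}
Let $\boxtimes$ denote the tensor product of $\Catp$. The functor
$\cY\mapsto E(\cY\boxtimes\cA)$ on $\Catp$ factorizes over $U$ by the theorem just
quoted. We therefore get a natural map of spectra
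\[K(\cY)\simeq\map(U(\Sp^{\omega}),U(\cY))\to\map(E(\cA),E(\cY\boxtimes\cA))\ .\]
We evaluate at $y$, take for $\cY$ the underlying category of $\cX$, and compose with
the map induced by $\cX\boxtimes\cA\to\cX\otimes\cA$.
\end{proof}

\subsection{Power functors}\label{secpower}

Let $H$ be a subgroup of finite index in $G$, and set $Z:=G/H$. The action groupoid of
$G$ on $Z$ is equivalent to $BH$. So an object $\cA$ of $H\Cat$ is the same as a
$G$-equivariant family $(\cA_{z})_{z\in Z}$. We define the multiplicative induction
\[N:H\Cat\to G\Cat\ ,\qquad N(\cA):=\bigotimes_{z\in Z}\cA_{z}\ .\]
Equivalently, $N(\cA)$ is the tensor power $\cA^{\otimes Z}$ with its action of
$H^{Z}\rtimes\mathrm{Sym}(Z)$, restricted along the homomorphism from $G$ determined by a
choice of coset representatives.

This construction makes sense in every symmetric monoidal $\infty$-category. It is
itself symmetric monoidal, and it commutes with symmetric monoidal functors. For an
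$H$-set $S$ it gives the $G$-set $N(S)=\prod_{z\in Z}S_{z}$, where $S_{z}$ is the fibre of
$G\times_{H}S\to Z$ over $z$. Consequently,
\begin{equation}\label{normsets}
N(\one)\simeq\one\ ,\qquad N(\cA[S])\simeq N(\cA)[N(S)]\ .
\end{equation}

\begin{prop}[Proposition \ref{power}]\label{power1}
Let $E$ be an invariant on $G\Cat$. Assume that $E\circ\Ind_{L}^{G}\simeq 0$ for every
subgroup $L$ of $G$ which does not act transitively on $Z$. Then $E\circ N$ is an
invariant on $H\Cat$.
\end{prop}
\begin{proof}
We have $N(0)\simeq0$. The functor $N$ preserves filtered colimits since the tensor
product does so in each variable. It remains to consider an exact sequence
$\cA\to\cB\to\cC$ in $H\Cat$. We regard $\cA$ as a subcategory of $\cB$ and set
$n:=|Z|$.

For a subset $Y$ of $Z$, we say that an object $b=\bigotimes_{z}b_{z}$ of $N(\cB)$ has
\emph{type} $Y$ if $b_{z}\in\cA_{z}$ for all $z$ in $Y$. It then also has type $Y'$ for
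every $Y'\subseteq Y$. Let $\cI_{m}$ be the thick subcategory of $N(\cB)$ generated by the
objects having a type with $m$ elements. We obtain a filtration by $G$-invariant
subcategories
\[N(\cA)\simeq\cI_{n}\subseteq\cI_{n-1}\subseteq\dots\subseteq\cI_{0}=N(\cB)\ ,\]
where the first equivalence follows from \eqref{tensor}.

We first calculate the morphisms in $\cI_{m}/\cI_{m+1}$ for $m<n$. Let $b'$ have type $Y'$
with $|Y'|=m$, and consider the ind-object
\[b'':=\bigotimes_{z\in Y'}b'_{z}\otimes\bigotimes_{z\notin Y'}\lambda b'_{z}\ .\]
Here $\lambda b'_{z}$ is formed with respect to $\cA_{z}\subseteq\cB_{z}$. The map
$b'\to b''$ is a composition of maps each of which changes one factor with index $z$
outside $Y'$. The fibre of such a map is a tensor product whose factors with index
$w$ in $Y'\cup\{z\}$ belong to $\widehat\cA_{w}$. So the fibre of $b'\to b''$ belongs to
$\widehat\cI_{m+1}$. On the other hand, let $b$ have type $Y$, and assume that there is an
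element $w$ in $Y\setminus Y'$. Then $\map(b_{w},\lambda b'_{w})\simeq0$, and
\eqref{tensor} gives
\begin{equation}\label{orth}
\map(b,b'')\simeq0\qquad\text{if $Y\not\subseteq Y'$}\ .
\end{equation}
This applies in particular to all generators of $\cI_{m+1}$. Hence $b'\to b''$ has the two
properties which characterize the localization with respect to
$\cI_{m+1}\subseteq\cI_{m}$. By \eqref{quotient} we conclude that
\begin{equation}\label{graded}
\map_{\cI_{m}/\cI_{m+1}}(b,b')\simeq\map(b,b'')\quad\text{for $b$ in $\cI_{m}$}\ .
\end{equation}

Let $m=0$. For $b=\bigotimes_{z}b_{z}$ the right-hand side of \eqref{graded} is the tensor
product of the modules $\map_{\cC_{z}}(b_{z},b'_{z})$. The equivariant functor
$N(\cB)\to N(\cC)$ annihilates $\cI_{1}$, so it induces a fully faithful functor
$\cI_{0}/\cI_{1}\to N(\cC)$. Since its image generates, it is an equivalence. We get a
fibre sequence
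\begin{equation}\label{fibre}
E(\cI_{1})\to E(N(\cB))\to E(N(\cC))\ .
\end{equation}

Now let $0<m<n$. For $|Y|=m$, let $\cD_{Y}$ be the thick subcategory of
$\cI_{m}/\cI_{m+1}$ generated by the objects of type $Y$. These subcategories generate the
quotient, and by \eqref{orth} and \eqref{graded} they are mutually orthogonal. The
quotient is therefore their direct sum. Since $g\cD_{Y}=\cD_{gY}$, we get an equivalence
\[\cI_{m}/\cI_{m+1}\simeq\bigoplus_{[Y]}\Ind_{G_{Y}}^{G}\cD_{Y}\]
in $G\Cat$. The sum runs over the $G$-orbits of $m$-element subsets of $Z$, and $G_{Y}$ is
the stabilizer of the subset $Y$. As $Y$ is neither empty nor all of $Z$, the group $G_{Y}$
is not transitive on $Z$. So $E(\cI_{m}/\cI_{m+1})\simeq0$ by assumption.

It follows that $E(N(\cA))\to E(\cI_{1})$ is an equivalence. Together with \eqref{fibre}
this proves the assertion.
\end{proof}

\section{The assembly map of an invariant}

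\subsection{The cofibre of the assembly map}\label{seccof}

A family of subgroups is a non-empty set of subgroups which is closed under conjugation
and under passing to subgroups. A non-empty $G$-set $T$ determines the family
\[\cF_{T}:=\{L\subseteq G\mid T^{L}\neq\emptyset\}\ .\]
Every family $\cF$ arises in this way, e.g., from $T=\coprod_{L\in\cF}G/L$. It will be
convenient to work with $G$-sets instead of families. In the following $T$, $T'$ and $S$
are non-empty.

Let $T^{\bullet+1}$ be the \v{C}ech nerve of $T\to *$. For an invariant $E$ we set
\[E_{T}(\cA):=\colim_{\Delta^{\mathrm{op}}}E(\cA[T^{\bullet+1}])\ .\]
The augmentation induces the \emph{assembly map} $E_{T}\to E$. We denote its cofibre by
$\Cof_{T}E$. Both $E_{T}$ and $\Cof_{T}E$ are invariants.

\begin{lem}\label{compare}
The map $E_{T}(\cA)\to E(\cA)$ is equivalent to the canonical map
\[\colim_{G/L\in G_{\cF_{T}}\Orb}E(\cA[G/L])\to E(\cA)\ .\]
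In particular, for $E=K_{\cC}$ and $\cA=\one$ it is the map \eqref{assembly} for the family
$\cF_{T}$.
\end{lem}
\begin{proof}
We regard a $G$-set $X$ as the presheaf of spaces $G/L\mapsto X^{L}$ on the orbit category.
It is the coproduct of the presheaves represented by its orbits. The functor
$X\mapsto E(\cA[X])$ preserves coproducts, so it is the restriction of a colimit preserving
functor on presheaves. The value of the presheaf $\colim_{\Delta^{\mathrm{op}}}T^{\bullet+1}$
at $G/L$ is contractible if $T^{L}\neq\emptyset$, and empty otherwise. Hence this presheaf is
the colimit of the representable presheaves over $G_{\cF_{T}}\Orb$.
\end{proof}

\begin{ddd}
We say that an invariant $E$ kills $T$ if $E(\cA[T])\simeq0$ for all $\cA$ in $G\Cat$. The
$G$-set $T$ is called detecting if every invariant which kills $T$ is zero.
\end{ddd}

\begin{lem}\label{detecting}
The following assertions are equivalent.
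\begin{enumerate}
\item\label{d1} $T$ is detecting.
\item\label{d2} Every invariant $E$ which kills $T$ satisfies $E(\one)\simeq0$.
\item\label{d3} The assembly map $E_{T}\to E$ is an equivalence for every invariant $E$.
\end{enumerate}
\end{lem}
\begin{proof}
If $E$ kills $T$, then so does $E(\cA\otimes-)$. This shows that \ref{d1} and \ref{d2} are
equivalent.

If $E$ kills $T$, then $E(\cA[T^{q+1}])\simeq E((\cA[T^{q}])[T])\simeq0$ for all $q\ge0$, and so
$E_{T}\simeq0$. Hence \ref{d3} implies \ref{d1}.

The augmented simplicial $G$-set $T\times T^{\bullet+1}\to T$ has an extra degeneracy. So
$\Cof_{T}E$ kills $T$ for every invariant $E$, and \ref{d1} implies \ref{d3}.
\end{proof}

\subsection{Group change}

The usual formal properties of isomorphism conjectures take the following form.

\begin{lem}\label{change}
Let $T$ and $T'$ be $G$-sets.
\begin{enumerate}
\item\label{c1} If $T$ is detecting and $\phi:G'\to G$ is a homomorphism, then the $G'$-set
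$\phi^{*}T$ is detecting.
\item\label{c2} If $T$ and $T'$ are detecting, then so is $T\times T'$.
\item\label{c3} If an invariant $E$ on $G\Cat$ kills $T$, and the restriction of $T$ to a
subgroup $L$ is detecting, then $E\circ\Ind_{L}^{G}\simeq0$.
\item\label{c4} If $T$ is detecting, and the restriction of $T'$ to the stabilizer of each
point of $T$ is detecting, then $T'$ is detecting.
\end{enumerate}
\end{lem}
\begin{proof}
For \ref{c1}, let $E$ be an invariant on $G'\Cat$ which kills $\phi^{*}T$. Then
$E\circ\phi^{*}$ kills $T$ and therefore vanishes. In particular $E(\one)\simeq0$, and we
apply Lemma \ref{detecting}.

For \ref{c2}, let $E$ kill $T\times T'$. Then the invariant $\cA\mapsto E(\cA[T])$ kills $T'$
and therefore vanishes. This means that $E$ kills $T$, so $E\simeq0$.

For \ref{c3}, note that $E\circ\Ind_{L}^{G}$ kills the restriction of $T$ by
\eqref{projection}.

For \ref{c4}, let $E$ kill $T'$. By \ref{c3} and \eqref{projection} we have
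$E(\cA[G/L])\simeq0$ for every orbit $G/L$ of $T$. Since $E$ preserves coproducts, it kills
$T$, so $E\simeq0$.
\end{proof}

\section{From K-theory to arbitrary invariants}

The goal of this section is Theorem \ref{detect}. The strategy follows \cite{Efimov}. We
resolve $\one$ by two categories with the property that every homotopy class of every
invariant on them comes from a $K_{0}$-class with suitable coefficients.

\subsection{Finite categories and their duals}

Let $\cR:=\one[G]\simeq\Ind_{\{e\}}^{G}\one$. It corepresents the functor sending $\cB$ in $G\Cat$
to the space of objects of $\cB$. For an object $b$ we denote the corresponding equivariant
functor by $\hat b:\cR\to\cB$.

\begin{ddd}
An object of $G\Cat$ is called finite if it belongs to the smallest full subcategory which
contains $\cR$ and is closed under finite colimits.
\end{ddd}

\begin{lem}\label{finite}
Finite objects are compact, and every object of $G\Cat$ is a filtered colimit of finite
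objects.
\end{lem}
\begin{proof}
Taking the space of objects preserves filtered colimits. So $\cR$ is compact, and hence so are
all finite objects. It follows that the ind-completion of the category of finite objects maps
to $G\Cat$ by a fully faithful, colimit preserving functor. It suffices to show that the right
adjoint of this functor is conservative.

Assume that an exact functor induces an equivalence on spaces of objects. Then it is essentially
surjective and induces equivalences on automorphism spaces. Using triangular matrices, we see that
$\Map(x,y)$ is naturally a retract of the automorphism space of $x\oplus y$. So the functor is
also fully faithful.
\end{proof}

For $\cA,\cB$ in $G\Cat$, let $\Fun_{G}(\cA,\cB)$ in $\Cat$ be the category of $k$-linear
equivariant functors. It is characterized by
\[\Map_{\Cat}(\cX,\Fun_{G}(\cA,\cB))\simeq\Map_{G\Cat}(\cX\otimes\cA,\cB)\ ,\]
where $\cX$ carries the trivial action. It sends colimits in $\cA$ to limits and preserves fully
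faithful functors in $\cB$. We have $\Fun_{G}(\cR,\cB)\simeq\cB$.

Right translation gives a second action of $G$ on $\cR$, which commutes with the first. It turns
\[\cA^{\vee}:=\Fun_{G}(\cA,\cR)\]
into an object of $G\Cat$. We also have a natural equivalence
\begin{equation}\label{unit}
(\cR\otimes\cB)_{hG}\simeq\cB\ ,\qquad[r\otimes b]\mapsto\hat b(r)\ .
\end{equation}
Here the orbits are formed for the second action on $\cR$ and the given action on $\cB$. The first
action on $\cR$ makes \eqref{unit} an equivalence in $G\Cat$. So the evaluation
$\cA^{\vee}\otimes\cA\to\cR$ induces a morphism
\begin{equation}\label{ev}
\mathrm{ev}:(\cA^{\vee}\otimes\cB)_{hG}\otimes\cA\to\cB
\end{equation}
in $G\Cat$. Its adjoint is a functor
\[\Theta_{\cA,\cB}:(\cA^{\vee}\otimes\cB)_{hG}\to\Fun_{G}(\cA,\cB)\ ,\qquad
[v\otimes b]\mapsto\hat b\circ v\ ,\]
which is natural in $\cA$ and $\cB$. The functors in its image are the trace-class functors.

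\begin{lem}\label{faithful}
If $\cA$ is finite, then $\Theta_{\cA,\cB}$ is fully faithful for every $\cB$.
\end{lem}
\begin{proof}
By \eqref{tensor} and \eqref{orbits}, the assertion for $\cA$ says that the map
\begin{equation}\label{thetamap}
\bigoplus_{g\in G}\map(v,gv')\otimes_{k}\map(b,gb')\to\map(\hat b\circ v,\hat b'\circ v')
\end{equation}
is an equivalence for all $v,v'$ in $\cA^{\vee}$ and $b,b'$ in $\cB$. This is clear for $\cA=0$. For
$\cA=\cR$ the functor $\Theta_{\cA,\cB}$ is the equivalence \eqref{unit}.

Now let $\cA$ be a push-out $\cA_{1}\sqcup_{\cA_{0}}\cA_{2}$, and assume the assertion for the
$\cA_{i}$. The categories $\cA^{\vee}$ and $\Fun_{G}(\cA,\cB)$ are the pull-backs of the corresponding
categories for the $\cA_{i}$. Mapping spectra in a pull-back of categories are pull-backs of mapping
spectra. Since direct sums and tensor products are exact, \eqref{thetamap} is the pull-back of the
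maps \eqref{thetamap} for the restrictions of $v$ and $v'$ to the $\cA_{i}$. So it is an equivalence.
\end{proof}

\subsection{A resolution of the tensor unit}

We order the set $\Pi:=G\times\mathbb{N}$ by declaring that $(g,i)<(g',i')$ if and only if $i<i'$. The
group $G$ acts on this poset by left translations. Every finite subset of $\Pi$ has an upper bound, so
$\Pi$ is weakly contractible.

Let $\cP$ in $G\Cat$ be the category of compact objects in $\Fun(\Pi^{\mathrm{op}},\Mod_{k})$. It is
generated by the representable objects $p_{x}$ for $x$ in $\Pi$, and
\begin{equation}\label{poset}
\map(p_{x},p_{x'})\simeq\begin{cases}k&x\le x'\ ,\\0&\text{otherwise}\ .\end{cases}
\end{equation}
The $G$-map $\Pi\to*$ induces a morphism $\cP\to\one$ in $G\Cat$. Let $\cK$ be the $G$-invariant thick
subcategory of $\cP$ generated by the cofibres of the maps $p_{x}\to p_{x'}$ for $x\le x'$.

\begin{lem}\label{resolution}
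The sequence $\cK\to\cP\to\one$ is exact.
\end{lem}
\begin{proof}
The ind-completion of $\cP/\cK$ is the right orthogonal of $\cK$ in $\Fun(\Pi^{\mathrm{op}},\Mod_{k})$.
It consists of the functors which invert all morphisms. On ind-completions, the right adjoint of
$\cP\to\one$ sends a module to the constant functor. Since $\Pi$ is weakly contractible, this right
adjoint is fully faithful, and its image is the right orthogonal just described.
\end{proof}

\begin{prop}\label{traceclass}
If $\cA$ is finite, then $\Theta_{\cA,\cP}$ and $\Theta_{\cA,\cK}$ are equivalences.
\end{prop}
\begin{proof}
In view of Lemma \ref{faithful} we must show essential surjectivity. We also know from this lemma
that the essential images are stable subcategories.

We start with $\cP$. Let $\cP_{n}$ be the $G$-invariant thick subcategory generated by the $p_{(g,i)}$
with $i<n$. Then $\cP_{0}=0$ and $\cP\simeq\colim_{n}\cP_{n}$. Consider the functor
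\[j_{n}:=\hat p_{(e,n)}:\cR\to\cP_{n+1}\ .\]
By \eqref{poset} it is fully faithful, and all maps from its image to objects of $\cP_{n}$ vanish. So
the right adjoint of the ind-completion of $j_{n}$ annihilates $\cP_{n}$ and sends $p_{(g,n)}$ to the
generator of $\cR$ indexed by $g$. It therefore restricts to a right adjoint $r_{n}:\cP_{n+1}\to\cR$.
This right adjoint and the counit $j_{n}r_{n}\to\mathrm{id}$ are $k$-linear and equivariant, since
$\Perf(k)$ is rigid and $G$ acts by equivalences. The cofibre $c_{n}$ of the counit annihilates the
objects $p_{(g,n)}$ and is the identity on $\cP_{n}$. Hence it takes values in $\cP_{n}$.

Let $f:\cA\to\cP$ be a morphism in $G\Cat$. Since $\cA$ is compact, $f$ takes values in some $\cP_{n}$.
We show by induction on $n$ that $f$ is in the image of $\Theta_{\cA,\cP}$. The case $n=0$ is trivial. If
$f$ takes values in $\cP_{n+1}$, then we have a fibre sequence
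\[j_{n}r_{n}f\to f\to c_{n}f\]
in $\Fun_{G}(\cA,\cP)$. Its first term is the image of $[r_{n}f\otimes p_{(e,n)}]$, and its last term is
in the image by the induction hypothesis. So $f$ is in the image.

We now turn to $\cK$. We have a commutative diagram
\[\xymatrix{
(\cA^{\vee}\otimes\cK)_{hG}\ar[r]\ar[d]^{\Theta_{\cA,\cK}}&
(\cA^{\vee}\otimes\cP)_{hG}\ar[r]\ar[d]^{\Theta_{\cA,\cP}}&
(\cA^{\vee}\otimes\one)_{hG}\ar[d]^{\Theta_{\cA,\one}}\\
\Fun_{G}(\cA,\cK)\ar[r]&\Fun_{G}(\cA,\cP)\ar[r]&\Fun_{G}(\cA,\one)}\]
whose upper row is exact by Lemma \ref{resolution}. Let $f$ be in $\Fun_{G}(\cA,\cK)$. By the first part
there is an object $\alpha$ such that $\Theta_{\cA,\cP}(\alpha)$ is the image of $f$. The image of
$\alpha$ in the upper right corner is annihilated by $\Theta_{\cA,\one}$. Since this functor is fully
faithful, that image is zero. So $\alpha$ comes from an object $\alpha'$ of
$(\cA^{\vee}\otimes\cK)_{hG}$. The lower left functor is fully faithful, and we conclude that
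$\Theta_{\cA,\cK}(\alpha')\simeq f$.
\end{proof}

\subsection{The detection theorem}

By Lemma \ref{detecting}, the following statement contains Theorem \ref{detect}.

\begin{theorem}[Theorem \ref{detect}]\label{detect1}
For a $G$-set $T$ the following assertions are equivalent.
\begin{enumerate}
\item\label{t1} $G$ satisfies the Farrell--Jones conjecture relative to $\cF_{T}$.
\item\label{t2} For every $\cC$ in $G\Cat$, the map \eqref{assembly} for $\cF_{T}$ is surjective on
$\pi_{0}$.
\item\label{t3} $T$ is detecting.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemmas \ref{compare} and \ref{detecting}, assertion \ref{t3} implies \ref{t1}. Clearly \ref{t1}
implies \ref{t2}.

We assume \ref{t2} and consider an invariant $E$ which kills $T$. Then $E_{T}\simeq0$. By Lemma
\ref{detecting} we must show that $E(\one)\simeq0$. By Lemma \ref{resolution} it suffices to show that
$E(\cB)\simeq0$ for $\cB=\cK$ and for $\cB=\cP$.

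Let $x$ be in $\pi_{j}E(\cB)$. By Lemma \ref{finite} there are a finite object $\cA$, a morphism
$f:\cA\to\cB$, and a class $y$ in $\pi_{j}E(\cA)$ such that $x=E(f)(y)$. By Proposition
\ref{traceclass} we have $f\simeq\Theta_{\cA,\cB}(\alpha)$ for some object $\alpha$ of
$(\cA^{\vee}\otimes\cB)_{hG}$.

Lemma \ref{action} and \eqref{ev} provide a map
\[\sigma:\Sigma^{j}K_{\cA^{\vee}}(\cD)=\Sigma^{j}K((\cA^{\vee}\otimes\cD)_{hG})
\xrightarrow{\ \tau_{y}\ }E((\cA^{\vee}\otimes\cD)_{hG}\otimes\cA)
\xrightarrow{E(\mathrm{ev})}E(\cD)\]
which is natural in $\cD$ in $G\Cat$. For $\cD=\cB$ it sends the class $[\alpha]$ in
$\pi_{0}K_{\cA^{\vee}}(\cB)$ to $E(\Theta_{\cA,\cB}(\alpha))(y)=x$. By naturality we get a commutative
square
\[\xymatrix{
\Sigma^{j}(K_{\cA^{\vee}})_{T}(\cB)\ar[r]\ar[d]&E_{T}(\cB)\ar[d]\\
\Sigma^{j}K_{\cA^{\vee}}(\cB)\ar[r]^-{\sigma}&E(\cB)\ .}\]
By Lemma \ref{compare}, the left vertical map is the $j$-fold suspension of \eqref{assembly} for the
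coefficients $\cC=\cA^{\vee}\otimes\cB$. So $[\alpha]$ lifts to the upper left corner by \ref{t2}. Since
$E_{T}(\cB)\simeq0$, we conclude that $x=0$.
\end{proof}

\section{The case of subgroups of finite index}

\subsection{Multiplicative induction of detecting sets}

\begin{prop}\label{normdetect}
Let $H$ be a subgroup of finite index in $G$. If $S$ is a detecting $H$-set, then $N(S)$ is a detecting
$G$-set.
\end{prop}
\begin{proof}
We argue by induction on the index, for all pairs $H\subseteq G$ at once. For index one there is nothing
to show. Set $Z:=G/H$ and $T:=N(S)$.

Let $L$ be a subgroup of $G$ which is not transitive on $Z$. We claim that the restriction of $T$ to $L$
is detecting. As an $L$-set, $T$ is the product over the $L$-orbits $O$ in $Z$ of the $L$-sets
\[T_{O}:=\prod_{z\in O}S_{z}\ .\]
Choose $z=gH$ in $O$. Its stabilizer in $L$ is $L_{z}=L\cap gHg^{-1}$, and $T_{O}$ is the multiplicative
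induction of $S_{z}$ from $L_{z}$ to $L$. The $L_{z}$-set $S_{z}$ is the pull-back of $S$ along the
homomorphism $L_{z}\to H$, $l\mapsto g^{-1}lg$. So it is detecting by Lemma \ref{change}.\ref{c1}. Since
$[L:L_{z}]=|O|<|Z|$, the induction hypothesis shows that $T_{O}$ is detecting. The claim now follows from
Lemma \ref{change}.\ref{c2}.

Let $E$ be an invariant on $G\Cat$ which kills $T$. By the claim and Lemma \ref{change}.\ref{c3}, we have
$E\circ\Ind_{L}^{G}\simeq0$ for every subgroup $L$ which is not transitive on $Z$. Hence $E\circ N$ is an
invariant on $H\Cat$ by Proposition \ref{power1}. This invariant kills $S$, because by \eqref{normsets}
\[E(N(\cA[S]))\simeq E(N(\cA)[T])\simeq0\ .\]
Since $S$ is detecting, we get $E\circ N\simeq0$. In particular $E(\one)\simeq E(N(\one))\simeq0$. By Lemma
\ref{detecting}, the $G$-set $T$ is detecting.
\end{proof}

\begin{theorem}[Theorem \ref{fam}]\label{fam1}
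Let $H$ be a subgroup of finite index in $G$. If $H$ satisfies the Farrell--Jones conjecture relative to
$\cF$, then $G$ satisfies it relative to $N(\cF)$.
\end{theorem}
\begin{proof}
Choose an $H$-set $S$ with $\cF_{S}=\cF$. It is detecting by Theorem \ref{detect1}. So $N(S)$ is detecting by
Proposition \ref{normdetect}. Applying Theorem \ref{detect1} again, we see that $G$ satisfies the conjecture
relative to $\cF_{N(S)}$.

It remains to identify this family. An $L$-fixed point of $N(S)$ amounts to the choice of an $L_{z}$-fixed
point of $S_{z}$ for one point $z$ in each $L$-orbit of $G/H$. For $z=gH$ such a point exists if and only if
$g^{-1}Lg\cap H$ has a fixed point in $S$. In view of \eqref{family} we get $\cF_{N(S)}=N(\cF)$.
\end{proof}

\begin{theorem}[Theorem \ref{main}]\label{main1}
Let $H$ be a subgroup of finite index in $G$. If $H$ satisfies the Farrell--Jones conjecture, then so does
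$G$.
\end{theorem}
\begin{proof}
For a subgroup $L$ of $G$, the group $g^{-1}Lg\cap H$ has finite index in $g^{-1}Lg$. So it is virtually cyclic
if and only if $L$ is. Hence $N$ sends the family of virtually cyclic subgroups of $H$ to that of $G$, and we
apply Theorem \ref{fam1}.
\end{proof}

\subsection{Wreath products and extensions}

In this subsection we use one known case of the conjecture: by \cite{BKW}, finitely generated abelian groups
satisfy it. This is shown there for all stable $\infty$-categories with an action, so it holds for every $k$.

\begin{kor}[Corollary \ref{cons}]\label{cons1}\mbox{}
\begin{enumerate}
\item\label{k1} A group satisfies the Farrell--Jones conjecture if and only if it satisfies the conjecture with
finite wreath products.
\item\label{k2} Let $\phi:G\to Q$ be a homomorphism. If $Q$ satisfies the conjecture, and if $\phi^{-1}(C)$ does
so for every trivial or infinite cyclic subgroup $C$ of $Q$, then $G$ satisfies the conjecture.
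\end{enumerate}
\end{kor}
\begin{proof}
We will use the following consequence of Theorem \ref{detect1} and Lemma \ref{change}.\ref{c4}. If $G$ has a
detecting $G$-set all of whose stabilizers satisfy the conjecture, then $G$ satisfies the conjecture. To see
this, take for $T'$ in that lemma a $G$-set with $\cF_{T'}=\VCyc$.

For \ref{k1}, assume that $H$ satisfies the conjecture, and let $F$ be a finite group. Choose an $H$-set $S$ with
$\cF_{S}=\VCyc$. It is detecting. By Lemma \ref{change}.\ref{c1} and \ref{change}.\ref{c2}, the $H^{F}$-set $S^{F}$ is
detecting, too. Its stabilizers are finite products of virtually cyclic groups. They contain finitely generated
abelian subgroups of finite index, so they satisfy the conjecture by Theorem \ref{main1}. Hence $H^{F}$ satisfies the
conjecture, and by Theorem \ref{main1} so does $H\wr F$. For the converse take the trivial group for $F$.

For \ref{k2}, choose a $Q$-set $T$ with $\cF_{T}=\VCyc$. Then $\phi^{*}T$ is detecting by Theorem \ref{detect1} and
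Lemma \ref{change}.\ref{c1}. Its stabilizers have the form $\phi^{-1}(V)$ for virtually cyclic subgroups $V$ of $Q$.
Such a group $V$ has a trivial or infinite cyclic subgroup $C$ of finite index. Then $\phi^{-1}(C)$ has finite index
in $\phi^{-1}(V)$, and the latter satisfies the conjecture by Theorem \ref{main1}.
\end{proof}

\begin{thebibliography}{BCKW}

\bibitem[BT13]{BT}
P.~Balmer and G.~Tabuada.
Fundamental isomorphism conjecture via non-commutative motives.
\emph{Math. Nachr.} 286 (2013).

\bibitem[BLRR14]{BLRR}
A.~Bartels, W.~L\"uck, H.~Reich and H.~R\"uping.
$K$- and $L$-theory of group rings over $GL_{n}(\mathbf{Z})$.
\emph{Publ. Math. IH\'ES} 119 (2014).

\bibitem[BR07]{BR}
A.~Bartels and H.~Reich.
Coefficients for the Farrell--Jones conjecture.
\emph{Adv. Math.} 209 (2007).

\bibitem[BGT13]{BGT}
A.~J. Blumberg, D.~Gepner and G.~Tabuada.
A universal characterization of higher algebraic $K$-theory.
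\emph{Geom. Topol.} 17 (2013).

\bibitem[Bun23]{Bunke}
U.~Bunke.
$K$-theory of crossed products via homotopy theory.
arXiv preprint, November 2023.

\bibitem[BCKW]{BCKW}
U.~Bunke, D.-C. Cisinski, D.~Kasprowski and C.~Winges.
Controlled objects in left-exact $\infty$-categories and the Novikov conjecture.
arXiv:1911.02338.

\bibitem[BKW]{BKW}
U.~Bunke, D.~Kasprowski and C.~Winges.
On the Farrell--Jones conjecture for localising invariants.
arXiv:2111.02490.

\bibitem[CEKN24]{CEKN}
S.~Chakraborty, S.~Echterhoff, J.~Kranz and S.~Nishikawa.
$K$-theory of noncommutative Bernoulli shifts.
\emph{Math. Ann.} 388 (2024).

\bibitem[DL98]{DL}
J.~F. Davis and W.~L\"uck.
Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory.
\emph{$K$-Theory} 15 (1998).

\bibitem[Efi25]{Efimov}
A.~I. Efimov.
Rigidity of the category of localizing motives.
arXiv preprint, 2025.

\bibitem[FJ93]{FJ}
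F.~T. Farrell and L.~E. Jones.
Isomorphism conjectures in algebraic $K$-theory.
\emph{J. Amer. Math. Soc.} 6 (1993).

\bibitem[FR00]{FR}
F.~T. Farrell and S.~K. Roushon.
The Whitehead groups of braid groups vanish.
\emph{Internat. Math. Res. Notices} (2000).

\bibitem[HR26]{HR}
K.~Hilman and M.~Ramzi.
Equivariant localizing motives and multiplicative norms on algebraic $K$-theory.
arXiv preprint, 2026.

\bibitem[L\"uc25]{Lueck}
W.~L\"uck.
\emph{Isomorphism conjectures in $K$- and $L$-theory}.
Springer, 2025.

\bibitem[NP25]{NP}
S.~Nishikawa and N.~Petrosyan.
Dehn fillings, equivariant homology, and the Baum--Connes conjecture.
arXiv preprint, 2025.

\bibitem[Rei22]{Reis}
J.~Reis.
An improvement of the Farrell--Jones conjecture for localising invariants.
arXiv preprint, 2022.

\end{thebibliography}

\end{document}
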